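\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ray}{\mathcal R}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Optimal higher order Cheeger inequalities]{Optimal higher order Cheeger inequalities for discrete and continuous magnetic Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $n$-way Cheeger constant of a magnetic Laplacian, defined through the frustration index, is at most $C\sqrt{\lambda_n\log(n+1)}$. This holds for normalized Laplacians on finite graphs with cyclic or $U(1)$ signatures and on closed Riemannian manifolds, and it replaces the factor $n^3$ of Lange, Liu, Peyerimhoff and Post. We deduce it from a stronger result: there are always $n$ disjointly supported functions with Rayleigh quotients at most $C\lambda_n\log(n+1)$. Both bounds are optimal up to the constant. The second one appears to be new even without a magnetic field. The method also applies to connection Laplacians of any rank.

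\smallskip
\noindent\emph{Keywords}: higher order Cheeger inequality; magnetic Laplacian; frustration index; Dirichlet eigenvalue; connection Laplacian.
\end{abstract}

\maketitle

\section{Introduction}

The inequality of Cheeger \cite{Cheeger} and its discrete versions \cite{AM,Dodziuk} turn a small spectral gap into a sparse cut. Miclo \cite{Miclo08} conjectured that $n$ small eigenvalues should likewise produce $n$ disjoint sparse cuts, and even $n$ disjointly supported functions of small energy. Let $h_n$ be the least possible maximal expansion of $n$ disjoint sets, and let $\Lambda_n$ be the least possible maximal Rayleigh quotient of $n$ disjointly supported functions. For the normalized Laplacian of a graph, Lee, Oveis Gharan and Trevisan \cite{LOT} confirmed the conjecture in the form
\[
h_n\le Cn^2\sqrt{\lambda_n},\qquad \Lambda_n\le Cn^6\lambda_n .
\]
They also proved $h_n\le C\sqrt{\lambda_{2n}\log(n+1)}$; see \cite{LRTV} for a closely related bound. On closed manifolds, Miclo \cite{Miclo15} obtained $h_n\le Cn^3\sqrt{\lambda_n}$ and $h_n\le C\log(n+1)\sqrt{\lambda_{2n}}$; see also the account in \cite{HM}.

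For cuts in graphs without signature, the optimal dependence on $n$ was found recently by Li \cite{Li}, who proved $h_n\le C\sqrt{\lambda_n\log(n+1)}$. As reported in \cite[Section 1]{Li}, this was preceded by a bound of Lau with the factor $(\log n)^{3/2}$, and by a weaker polylogarithmic bound of Li whose proof also produces disjointly supported functions. The proof in \cite{Li} improves sets by minimum cuts. Its conclusion bounds $\Lambda_n$ only by a multiple of $\sqrt{\lambda_n\log(n+1)}$.

In the presence of a magnetic field, a cluster must have a small boundary and must also be almost balanced. Building on work for signed graphs \cite{Liu,AtayLiu}, Lange, Liu, Peyerimhoff and Post \cite{LLPP} measured the second requirement by the frustration index and introduced the corresponding constants $h_n^s(\mu)$ on graphs and $h_n^{\boldsymbol\alpha}$ on manifolds. Their higher order Cheeger inequalities \cite[Theorems 5.1 and 7.7]{LLPP} read
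\[
h_n^s(\mu)\le Cn^3\sqrt{d_\mu\lambda_n(\Delta^s_\mu)},\qquad
h_n^{\boldsymbol\alpha}\le Cn^3\sqrt{\lambda_n(\Delta^{\boldsymbol\alpha})}.
\]
We are not aware of a later improvement for general signatures or potentials.

In this paper, we replace $n^3$ by $\sqrt{\log(n+1)}$ in both inequalities (Theorems \ref{thm:cheeger} and \ref{thm:manifold}). This is a consequence of the estimate
\begin{equation}\label{eq:intro}
\Lambda_n\le C\log(n+1)\,\lambda_n ,
\end{equation}
which we prove for all magnetic Laplacians on finite graphs and closed manifolds (Theorems \ref{thm:dirichlet} and \ref{thm:manifold}). All these bounds have the optimal order in $n$ (Proposition \ref{pro:sharp} and Remark \ref{rmk:sphere}). For the trivial signature, \eqref{eq:intro} is the sharp form of Miclo's conjecture on disjointly supported functions, and it implies Li's theorem. For the Laplace--Beltrami operator, it improves both bounds of \cite{Miclo15} quoted above.

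The argument also covers connection Laplacians of rank $r$, whose first Cheeger inequality is due to Bandeira, Singer and Spielman \cite{BSS}. Here we obtain $\Lambda_n\le Cr\log(n+1)\lambda_{(n-1)r+1}$. This is optimal in $n$ for fixed $r$, and optimal in $r$ for fixed $n\ge2$. We do not determine the optimal factor when $r$ and $n$ grow together (Remark \ref{rmk:gap}).

Our proof extracts the functions one at a time, and each of them costs exactly $r$ dimensions of the space of test functions. Several ingredients have a history. The radial distance of a spectral embedding and its spreading property come from \cite{LOT}, and their projective versions from \cite{Liu,LLPP}. Gaussian rounding and Gaussian threshold sets are used in \cite{CMM,LRTV,MMSV}. A decreasing sequence of subspaces appears in \cite{Li}. The trace of a matrix exponential is the potential of \cite{AW,AK}. The new step is to let this potential deform the spectral embedding, and to show that a suitable Gaussian threshold set of the deformed embedding hardly affects the test functions vanishing at one well chosen point.

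Section \ref{sec:notation} fixes the notation. Section \ref{sec:constants} introduces the Cheeger and Dirichlet constants and compares them. The inequalities for graphs are proved in Section \ref{sec:main}, and their optimality in Section \ref{sec:sharp}. Section \ref{sec:manifold} treats manifolds.

\section{Notation and basic spectral theory}\label{sec:notation}

Let $G=(V,E)$ be a finite simple graph with $N$ vertices, symmetric edge weights $w_{uv}>0$ and a vertex measure $\mu:V\to(0,\infty)$. We write $[n]=\{1,\dots,n\}$ and
\[
\int h\,d\mu=\sum_{u\in V}h(u)\mu(u),\qquad d_\mu=\max_{u\in V}\frac1{\mu(u)}\sum_{v\sim u}w_{uv}.
\]
The group $\Gamma$ is either the group $S_k^1$ of $k$-th roots of unity, in which case we put $r=1$, or the unitary group $U(r)$. A \emph{signature} $s$ assigns to every oriented edge $(u,v)$ an element $s_{uv}\in\Gamma$, with $s_{vu}=s_{uv}^{-1}$. On functions $f:V\to\C^r$ we consider
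\[
\Delta_\mu^sf(u)=\frac1{\mu(u)}\sum_{v\sim u}w_{uv}\bigl(f(u)-s_{uv}f(v)\bigr).
\]
For $\Gamma=U(1)$ this is the discrete magnetic Laplacian. The operator is self-adjoint for the norm $\norm f_\mu^2=\int|f|^2d\mu$. Its quadratic form and Rayleigh quotient are
\[
Q(f)=\sum_{\{u,v\}\in E}w_{uv}|f(u)-s_{uv}f(v)|^2,\qquad \Ray(f)=\frac{Q(f)}{\norm f_\mu^2},
\]
and its eigenvalues are $0\le\lambda_1(\Delta^s_\mu)\le\dots\le\lambda_{rN}(\Delta_\mu^s)$.

For a linear map $T$ between finite dimensional Hilbert spaces, $\norm T$ is always the Hilbert--Schmidt norm, and $|T|=(T^*T)^{1/2}$. The form $Q$ is extended to matrix valued functions by means of this norm. We use two standard facts on Hermitian matrices \cite[Sections IX.3 and III.1]{Bhatia}. The first is the Golden--Thompson inequality $\tr e^{A+B}\le\tr(e^Ae^B)$. The second is interlacing: the $l$-th largest eigenvalue of a compression of $A$ to a subspace is at most the $l$-th largest eigenvalue of $A$. We also need the following inequality.

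\begin{Lem}[Araki--Yamagami \cite{AY}]\label{lem:AY}
Linear maps $S,T$ between the same spaces satisfy $\bigl\Vert\,|S|-|T|\,\bigr\Vert\le\sqrt2\,\norm{S-T}$.
\end{Lem}

\begin{proof}
If $X,Y$ are Hermitian with orthonormal eigenbases $(x_a),(y_b)$ and eigenvalues $(\alpha_a),(\beta_b)$, then
\[
\bigl\Vert\,|X|-|Y|\,\bigr\Vert^2=\sum_{a,b}(|\alpha_a|-|\beta_b|)^2|\langle x_a,y_b\rangle|^2\le\norm{X-Y}^2.
\]
Take $X=\bigl(\begin{smallmatrix}0&S^*\\S&0\end{smallmatrix}\bigr)$ and $Y=\bigl(\begin{smallmatrix}0&T^*\\T&0\end{smallmatrix}\bigr)$. The upper left block of $|X|-|Y|$ is $|S|-|T|$.
\end{proof}

\section{Frustration index, Cheeger constants and Dirichlet constants}\label{sec:constants}

Put $\mathbb S=S_k^1$ if $\Gamma=S_k^1$, and let $\mathbb S$ be the unit sphere of $\C^r$ if $\Gamma=U(r)$. For $r=1$, the next definition is that of \cite[Section 3]{LLPP}. For $r>1$, it follows \cite{BSS} in using unit vector fields.

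\begin{Def}
Let $\emptyset\ne V_1\subseteq V$, and let $E_1$ be the set of edges inside $V_1$. The \emph{frustration index} of $V_1$ is
\[
\iota^s(V_1)=\min_{\tau:V_1\to\mathbb S}\sum_{\{u,v\}\in E_1}w_{uv}|\tau(u)-s_{uv}\tau(v)|.
\]
With $|E(V_1,V_1^c)|$ denoting the total weight of the edges leaving $V_1$, we set
\[
\phi_\mu^s(V_1)=\frac{\iota^s(V_1)+|E(V_1,V_1^c)|}{\mu(V_1)},\qquad
h_n^s(\mu)=\min\,\max_{l\in[n]}\phi_\mu^s(V_l).
\]
The minimum runs over all pairwise disjoint nonempty sets $V_1,\dots,V_n\subseteq V$. We call $h_n^s(\mu)$ the \emph{$n$-way Cheeger constant}.
\end{Def}

\begin{Def}
The \emph{$n$-way Dirichlet constant} is
\[
\Lambda_n^s(\mu)=\min\,\max_{l\in[n]}\Ray(\psi_l),
\]
where the minimum runs over all nonzero $\psi_1,\dots,\psi_n:V\to\C^r$ with pairwise disjoint supports.
\end{Def}

For the trivial signature this is Miclo's Dirichlet connectivity spectrum \cite{Miclo08,Miclo15}. The second inequality below is essentially \cite[Lemmas 4.4 and 4.8]{LLPP}. We include a proof which covers all ranks.

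\begin{Pro}\label{pro:compare}
For every $n\in[N]$,
\[
\lambda_n(\Delta_\mu^s)\le2\Lambda_n^s(\mu)\qquad\text{and}\qquad h_n^s(\mu)\le2\sqrt{2d_\mu\Lambda_n^s(\mu)}.
\]
\end{Pro}

\begin{proof}
An edge meets at most two of the disjoint supports, so $Q(\sum a_l\psi_l)\le2\sum|a_l|^2Q(\psi_l)$. The min-max principle gives the first inequality.

For the second, it suffices to find in the support of any $f\not\equiv0$ a nonempty set with $\phi_\mu^s\le2\sqrt{2d_\mu\Ray(f)}$. Put $\hat f=f/|f|$ on the support. For $z\ge0$ let $V_z=\{|f|^2>z\}$, with induced edge set $E_z$. We claim that
\begin{equation}\label{eq:round}
\iota^s(V_z)\le\frac\pi2\sum_{\{u,v\}\in E_z}w_{uv}|\hat f(u)-s_{uv}\hat f(v)|.
\end{equation}
For $\Gamma=U(r)$, take $\tau=\hat f$. For $\Gamma=S_k^1$, let $Y(e^{i\alpha})=\exp(\frac{2\pi i}k\lfloor\frac{k\alpha}{2\pi}\rfloor)$. This map commutes with multiplication by $S_k^1$. If $\zeta$ is uniform on the unit circle and $z_1,z_2\in U(1)$ form the angle $\alpha\in[0,\pi]$, then $\Ex|Y(\zeta z_1)-Y(\zeta z_2)|\le\alpha\le\frac\pi2|z_1-z_2|$. Averaging over $\tau=Y(\zeta\hat f)$ proves \eqref{eq:round}.

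Consider an edge with $a=|f(u)|\ge b=|f(v)|$, and put $\delta=|f(u)-s_{uv}f(v)|$. We have $a-b\le\delta$. If $b>0$, we also have $b|\hat f(u)-s_{uv}\hat f(v)|\le\delta$, because $\delta^2=(a-b)^2+ab|\hat f(u)-s_{uv}\hat f(v)|^2$. After integrating \eqref{eq:round} and the boundary term over $z$, this edge therefore contributes at most $w_{uv}(\frac\pi2b\delta+a^2-b^2)\le2w_{uv}(a+b)\delta$. By Cauchy--Schwarz,
\[
\int_0^\infty\bigl(\iota^s(V_z)+|E(V_z,V_z^c)|\bigr)dz\le2\sqrt{2d_\mu Q(f)}\,\norm f_\mu .
\]
Since $\int_0^\infty\mu(V_z)\,dz=\norm f_\mu^2$, one of the nonempty sets $V_z$ is as required.
\end{proof}

\section{Spectral clustering via Gaussian cut-off functions}\label{sec:main}

This section is devoted to the following two theorems.

\begin{Thm}\label{thm:dirichlet}
There is an absolute constant $C$ such that, for every finite graph with a signature in $S_k^1$ or $U(r)$ and every $n\in[N]$,
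\[
\Lambda_n^s(\mu)\le C\,r\log(n+1)\,\lambda_{(n-1)r+1}(\Delta_\mu^s).
\]
In particular, $\frac12\lambda_n(\Delta_\mu^s)\le\Lambda_n^s(\mu)\le C\log(n+1)\lambda_n(\Delta_\mu^s)$ if $r=1$.
\end{Thm}

\begin{Thm}\label{thm:cheeger}
There is an absolute constant $C$ such that, for every finite graph with a signature in $S_k^1$ or $U(1)$ and every $n\in[N]$,
\[
\frac12\lambda_n(\Delta_\mu^s)\le h_n^s(\mu)\le C\sqrt{\log(n+1)\,d_\mu\,\lambda_n(\Delta_\mu^s)}.
\]
For signatures in $U(r)$, we have $h_n^s(\mu)\le C\sqrt{r\log(n+1)\,d_\mu\,\lambda_{(n-1)r+1}(\Delta_\mu^s)}$.
\end{Thm}

The lower bound in Theorem \ref{thm:cheeger} is part of \cite[Theorem 5.1]{LLPP}. The upper bounds follow from Theorem \ref{thm:dirichlet} and Proposition \ref{pro:compare}. Thus only Theorem \ref{thm:dirichlet} needs a proof.

We shall construct functions $\theta_1,\dots,\theta_n:V\to[0,2]$ in turn. The $q$-th localized function will live where $\theta_q>1$ and all earlier $\theta_l$ are below $1$. To be able to continue, we maintain a space of test functions on which the earlier cut-offs have little effect.

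Throughout, we fix $n$ and numbers $\lambda,t>0$ with
\begin{equation}\label{eq:t}
t^2\ge256\log(n+1).
\end{equation}
The effect of a cut-off $\theta:V\to[0,2]$ is measured by its \emph{cost density}
\begin{equation}\label{eq:cost}
c_\theta=\one_{\{\theta>0\}}+\frac{|\nabla^+\theta|^2}{t^2\lambda},\qquad
|\nabla^+\theta|^2(u)=\frac1{\mu(u)}\sum_{v\sim u}w_{uv}\bigl(\theta(u)-\theta(v)\bigr)_+^2 .
\end{equation}
Note that $c_\theta$ vanishes wherever $\theta$ does.

In Subsections \ref{sub:metric}--\ref{sub:local} we also fix the following data:
\begin{itemize}
\item a space $W$ of functions $V\to\C^r$, of dimension $j\in[nr]$ and equipped with the norm $\norm\cdot_\mu$, such that $Q(f)\le\lambda\norm f_\mu^2$ for all $f\in W$;
\item a positive semidefinite operator $\rho$ on $W$ with $\tr\rho=1$.
\end{itemize}

\subsection{A weighted embedding and its metric}\label{sub:metric}

Let $F(x):W\to\C^r$ be the evaluation map $f\mapsto f(x)$, and put
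\[
\Sigma=I+j\rho,\qquad H(x)=F(x)\Sigma^{1/2}.
\]
Summing over an orthonormal basis of $W$, we find for every operator $T$ on $W$ that
\begin{equation}\label{eq:iso}
\int\norm{F(x)T}^2d\mu(x)=\norm T^2,\qquad Q(FT)\le\lambda\norm T^2.
\end{equation}
Let $\mathcal H$ be the orthogonal sum of the real Hilbert space of Hermitian operators on $W$ and of $\R$. With $\varepsilon=\sqrt{j/\mu(V)}$, define
\[
U(x)=\bigl(|H(x)|,\varepsilon\bigr)\in\mathcal H,\qquad m(x)=\norm{U(x)},\qquad P(x)=\frac{U(x)}{m(x)},
\]
and $d_H(x,y)=\norm{P(x)-P(y)}$. The extra coordinate only serves to keep $m$ positive. For $r=1$, the operator $|H(x)|$ is a multiple of the projection onto a line, so $d_H$ is a weighted and regularized version of the projective metric in \cite{LLPP}. Since $\Sigma\ge I$ and $\tr\Sigma=2j$, we have $\norm{F(x)}\le m(x)$, and \eqref{eq:iso} gives
\begin{equation}\label{eq:masses}
\int\norm F^2d\mu=j,\qquad\int m^2d\mu=3j,\qquad Q(F)\le j\lambda,\qquad Q(H)\le2j\lambda.
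\end{equation}

\begin{Lem}\label{lem:energy}
The function $\norm{\nabla P}^2(u)=\mu(u)^{-1}\sum_{v\sim u}w_{uv}d_H(u,v)^2$ satisfies
\[
\int m^2\norm{\nabla P}^2d\mu\le32j\lambda.
\]
\end{Lem}

\begin{proof}
We have $m(u)(P(u)-P(v))=U(u)-U(v)+(m(v)-m(u))P(v)$ and $|s_{uv}H(v)|=|H(v)|$. Hence Lemma \ref{lem:AY} yields
\[
m(u)\,d_H(u,v)\le2\norm{U(u)-U(v)}\le2\sqrt2\,\norm{H(u)-s_{uv}H(v)}.
\]
Each edge is counted twice, so the integral is at most $16Q(H)$.
\end{proof}

The next lemma says that functions vanishing at $x$ are small near $x$.

\begin{Lem}\label{lem:kernel}
For every $x\in V$ there is an operator $R_x$ on $W$ such that $R_xf=f$ whenever $f(x)=0$, and
\[
\norm{F(y)R_x\Sigma^{1/2}}\le m(y)\,d_H(x,y)\qquad\text{for all }y\in V.
\]
\end{Lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\ker H(x)$, and let $R_x=\Sigma^{1/2}\Pi\Sigma^{-1/2}$. If $f(x)=0$, then $\Sigma^{-1/2}f\in\ker H(x)$, so $R_xf=f$. Moreover, $F(y)R_x\Sigma^{1/2}=H(y)\Pi$ and $|H(x)|\Pi=0$. Thus
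\[
\norm{H(y)\Pi}=\bigl\Vert\,|H(y)|\Pi\bigr\Vert=m(y)\Bigl\Vert\Bigl(\frac{|H(y)|}{m(y)}-\frac{|H(x)|}{m(x)}\Bigr)\Pi\Bigr\Vert\le m(y)\,d_H(x,y).\qedhere
\]
\end{proof}

The measure $\norm H^2d\mu$ may be concentrated at a single point. The following measure is well spread for every choice of $\rho$:
\[
d\nu_0=\bigl(\norm F^2-\tfrac18m^2\bigr)_+d\mu .
\]

\begin{Lem}[Spreading]\label{lem:spread}
For every $y\in V$,
\[
\int d_H(x,y)^2\,e^{-t^2d_H(x,y)^2/16}\,d\nu_0(x)\le\frac{24r}{t^2}.
\]
\end{Lem}

\begin{proof}
Let $K$ be the orthogonal projection onto $\ker F(y)$. Then $K=(R_y\Sigma^{1/2})(\Sigma^{-1/2}K)$, and the second factor is a contraction. So $\norm{F(x)K}\le m(x)d_H(x,y)$ by Lemma \ref{lem:kernel}. On the ball $\mathcal B=\{x: d_H(x,y)^2\le\frac18\}$, it follows that
\[
\norm{F(x)}^2-\tfrac18m(x)^2\le\norm{F(x)}^2-\norm{F(x)K}^2=\norm{F(x)(I-K)}^2.
\]
By \eqref{eq:iso}, $\nu_0(\mathcal B)\le\norm{I-K}^2=\operatorname{rank}F(y)\le r$. Since $\nu_0(V)\le j\le nr$, condition \eqref{eq:t} gives
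\[
\int e^{-t^2d_H(x,y)^2/32}d\nu_0(x)\le r+nr\,e^{-t^2/256}\le2r.
\]
To conclude, use $ze^{-t^2z/32}\le12/t^2$ for $z\ge0$.
\end{proof}

\subsection{Random cut-off functions}\label{sub:gauss}

Let $g$ be a standard Gaussian vector in $\mathcal H$. Each $Z_x=\langle g,P(x)\rangle$ is a standard normal variable. We define
\begin{equation}\label{eq:theta}
\theta(x)=\min\{2,\ t\,(Z_x-t)_+\}.
\end{equation}
Let $\varphi$ be the standard normal density, let $\Psi(z)=\int_z^\infty\varphi$, and put $p=\Psi(t)$. We recall that $\varphi(t)/(t+1/t)\le p\le\varphi(t)/t$. We also recall that $e^{z^2/2}\Psi(z)=(2\pi)^{-1/2}\int_0^\infty e^{-za-a^2/2}da$ is decreasing in $z$.

\begin{Lem}\label{lem:gauss}
For all $x,y\in V$,
\begin{itemize}
\item[(i)] $\Pb(\theta(x)>0)=p$ and $\Pb(\theta(x)=2)\ge e^{-4}p$;
\item[(ii)] $\Pb(\theta(x)>0,\ \theta(y)>0)\le p\,e^{-t^2d_H(x,y)^2/8}$;
\item[(iii)] $\bigl(\Ex\,|\nabla^+\theta|^4(y)\bigr)^{1/2}\le7\sqrt p\,t^2\,\norm{\nabla P}^2(y)$.
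\end{itemize}
\end{Lem}

\begin{proof}
(i) Since $t>3$, we have $\Psi(t+2/t)\ge t^{-1}\varphi(t+3/t)\ge e^{-4}\varphi(t)/t\ge e^{-4}p$.

(ii) Put $d=d_H(x,y)<2$. The event implies $Z_x+Z_y>2t$, and $Z_x+Z_y$ has variance $4-d^2$. With $z=2t/\sqrt{4-d^2}$, its probability is at most $\Psi(z)\le pe^{-(z^2-t^2)/2}\le pe^{-t^2d^2/8}$.

(iii) Let $v\sim y$ and $d=d_H(y,v)$. Write $P(y)-P(v)=\frac12d^2P(y)+b$, where $b\perp P(y)$ and $\norm b\le d$. The variable $\langle g,b\rangle$ is independent of $Z_y$. Using $\min\{2,a\}\le\sqrt{2a}$, we get
\begin{align*}
\bigl(\theta(y)-\theta(v)\bigr)_+&\le\one_{\{Z_y>t\}}\min\bigl\{2,\ \tfrac12td^2Z_y+t|\langle g,b\rangle|\bigr\}\\
&\le\one_{\{Z_y>t\}}\bigl(d\sqrt{t|Z_y|}+t|\langle g,b\rangle|\bigr).
\end{align*}
Now $\Ex[Z_y^2\one_{\{Z_y>t\}}]=t\varphi(t)+p\le2t^2p$ and $\Ex\langle g,b\rangle^4\le3d^4$. Therefore
\[
\Ex\bigl(\theta(y)-\theta(v)\bigr)_+^4\le8(2+3)\,p\,t^4d^4\le49\,p\,t^4d^4 .
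\]
Sum over $v\sim y$, using the triangle inequality in $L^2(\Pb)$.
\end{proof}

Put $\sigma=1+7\norm{\nabla P}^2/\lambda$. Lemma \ref{lem:energy} and \eqref{eq:masses} give
\begin{equation}\label{eq:sigma}
\int m^2\sigma\,d\mu\le227j.
\end{equation}
By (i) and (iii), $(\Ex\,c_\theta(y)^2)^{1/2}\le\sqrt p\,\sigma(y)$. As $c_\theta(y)=0$ unless $\theta(y)>0$, Cauchy--Schwarz together with (i) and (ii) yields
\begin{equation}\label{eq:twopoint}
\Ex\,c_\theta(y)\le p\,\sigma(y),\qquad
\Ex\bigl[\one_{\{\theta(x)>0\}}c_\theta(y)\bigr]\le p\,\sigma(y)\,e^{-t^2d_H(x,y)^2/16}.
\end{equation}

\subsection{Localization of the map $F$}\label{sub:local}

Let $\theta_1,\dots,\theta_{q-1}:V\to[0,2]$ be fixed functions, where $q=1$ is allowed, and put $c=\sum_{l<q}c_{\theta_l}$. With the random function $\theta$ from \eqref{eq:theta}, define
\[
\kappa=\bigl(\min\{\theta-1,\ 1-\theta_1,\dots,\ 1-\theta_{q-1}\}\bigr)_+:V\to[0,1].
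\]

\begin{Lem}\label{lem:local}
We have
\[
\Ex\,Q(\kappa F)\le4p\Bigl(Q(F)+t^2\lambda\int\norm F^2c\,d\mu\Bigr)+2t^2\lambda\;\Ex\int\norm F^2c_\theta\,d\mu .
\]
\end{Lem}

\begin{proof}
For an edge $\{u,v\}$ put $a_{uv}=\min\{\norm{F(u)},\norm{F(v)}\}$. Then
\[
\norm{\kappa(u)F(u)-\kappa(v)s_{uv}F(v)}^2\le2\norm{F(u)-s_{uv}F(v)}^2+2a_{uv}^2|\kappa(u)-\kappa(v)|^2
\]
and
\[
|\kappa(u)-\kappa(v)|^2\le|\theta(u)-\theta(v)|^2+\sum_{l<q}|\theta_l(u)-\theta_l(v)|^2.
\]
The edge contributes to $Q(\kappa F)$ only if $\theta(u)>0$ or $\theta(v)>0$. This event has probability at most $2p$, and we keep its indicator in front of all terms not involving $\theta$. Finally, for any $\vartheta:V\to[0,2]$, assigning each edge to an endpoint where $\vartheta$ is larger shows that
\[
\sum_{\{u,v\}\in E}w_{uv}a_{uv}^2|\vartheta(u)-\vartheta(v)|^2\le\int\norm F^2|\nabla^+\vartheta|^2d\mu\le t^2\lambda\int\norm F^2c_\vartheta\,d\mu .
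\]
Apply this to $\theta$ and to each $\theta_l$.
\end{proof}

We can now carry out one step of the construction. Set $C_0=10^6$.

\begin{Pro}\label{pro:step}
Assume that
\begin{equation}\label{eq:hyp}
\int|f|^2c\,d\mu\le\tfrac18\norm f_\mu^2\qquad\text{for all }f\in W.
\end{equation}
Then there are a function $\theta_q:V\to[0,2]$, a nonzero function $\psi_q:V\to\C^r$, a point $x\in V$ and a positive semidefinite operator $B$ on $W$ such that
\begin{itemize}
\item[(i)] $\psi_q$ vanishes outside $\{\theta_q>1\}\cap\bigcap_{l<q}\{\theta_l<1\}$, and $\Ray(\psi_q)\le C_0t^2\lambda$;
\item[(ii)] $\langle Bf,f\rangle=\int|f|^2c_{\theta_q}d\mu$ for all $f\in W$ with $f(x)=0$;
\item[(iii)] $\tr B+j\tr(\rho B)\le C_0r/t^2$.
\end{itemize}
\end{Pro}

\begin{proof}
Summing \eqref{eq:hyp} over an orthonormal basis gives $\int\norm F^2c\,d\mu\le j/8$. Let $\nu$ be the restriction of $\nu_0$ to the set where all of $\theta_1,\dots,\theta_{q-1}$ vanish. Outside this set $c\ge1$, so \eqref{eq:masses} implies
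\[
\nu(V)\ge j-\tfrac18j-\tfrac38j=\tfrac12j.
\]
Consider the random variable $X=\nu(\{\theta=2\})$. We have $\kappa=1$ at the points counted by $X$. Together with Lemma \ref{lem:gauss}(i), this gives
\begin{equation}\label{eq:X}
\int\norm{\kappa F}^2d\mu\ge X,\qquad\Ex X\ge\tfrac12e^{-4}pj.
\end{equation}
Next, Lemma \ref{lem:local}, \eqref{eq:sigma} and \eqref{eq:twopoint} show that
\begin{equation}\label{eq:EQ}
\Ex\,Q(\kappa F)\le4pj\lambda+\tfrac12pjt^2\lambda+454\,pjt^2\lambda\le460\,pjt^2\lambda .
\end{equation}
Finally, put $L(x)=\int m(y)^2d_H(x,y)^2c_\theta(y)\,d\mu(y)$. We use \eqref{eq:twopoint}, integrate first in $x$ by Lemma \ref{lem:spread}, and then in $y$ by \eqref{eq:sigma}. The result is
\begin{equation}\label{eq:EL}
\Ex\int_{\{\theta=2\}}L\,d\nu\le p\,\frac{24r}{t^2}\int m^2\sigma\,d\mu\le5448\,\frac{pjr}{t^2}.
\end{equation}
Since $460+5448<\frac12e^{-4}C_0$, it follows from \eqref{eq:X}--\eqref{eq:EL} that for some value of $g$,
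\begin{equation}\label{eq:choice}
\frac{Q(\kappa F)}{t^2\lambda}+\frac{t^2}r\int_{\{\theta=2\}}L\,d\nu<C_0X.
\end{equation}
Fix this value, and let $\theta_q=\theta$.

Let $f_1,\dots,f_j$ be an orthonormal basis of $W$. By \eqref{eq:choice} and \eqref{eq:X},
\[
\sum_aQ(\kappa f_a)<C_0t^2\lambda\sum_a\norm{\kappa f_a}_\mu^2 .
\]
The strict inequality holds for at least one index $a$. Then $\psi_q=\kappa f_a$ is nonzero and satisfies (i).

Inequality \eqref{eq:choice} also shows that $X>0$ and that $L(x)\le C_0r/t^2$ for some $x$. For this point, define
\[
B=\int R_x^*F(y)^*F(y)R_x\,c_\theta(y)\,d\mu(y).
\]
Lemma \ref{lem:kernel} gives (ii). It also gives
\[
\tr(\Sigma B)=\int\norm{F(y)R_x\Sigma^{1/2}}^2c_\theta(y)\,d\mu(y)\le L(x),
\]
which proves (iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:dirichlet}}\label{sub:proof}

Let $\lambda>\lambda_{(n-1)r+1}(\Delta_\mu^s)$, and choose
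\[
\beta=24\log(n+1),\qquad t^2=C_0r\beta .
\]
Then \eqref{eq:t} holds. Put $j_q=(n-q)r+1$ for $q\in[n]$, and let $W_1$ be spanned by the first $j_1$ eigenfunctions. We construct spaces $W_1\supset\dots\supset W_n$ with $\dim W_q=j_q$, together with functions $\theta_q$ and $\psi_q$.

Suppose that $W_q$ and $\theta_1,\dots,\theta_{q-1}$ are known. Define an operator $A_q\ge0$ on $W_q$ and a number $\Phi_q$ by
\[
\langle A_qf,f\rangle=\beta\sum_{l<q}\int|f|^2c_{\theta_l}\,d\mu,\qquad\Phi_q=1+\tr(e^{A_q}-I).
\]
Our induction hypothesis is
\begin{equation}\label{eq:ind}
\Phi_q\le(2q-1)\prod_{l<q}\Bigl(1+\frac2{j_l}\Bigr).
\end{equation}
It holds for $q=1$, since $A_1=0$.

Because $j_l\ge n-l+1$, the product in \eqref{eq:ind} is at most $\prod_{a=2}^n(1+2/a)=(n+1)(n+2)/6$. Hence $\Phi_q\le(n+1)^3$. As $A_q\ge0$, every eigenvalue of $A_q$ is at most $\log\Phi_q\le3\log(n+1)=\beta/8$. This is precisely \eqref{eq:hyp} for $W=W_q$. We may therefore apply Proposition \ref{pro:step} with
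\[
W=W_q,\qquad\rho=\frac{e^{A_q}}{\tr e^{A_q}},
\]
and we obtain $\theta_q$, $\psi_q$, $x$ and $B$.

If $q<n$, let $W_{q+1}$ be any subspace of $\{f\in W_q: f(x)=0\}$ of dimension $j_q-r=j_{q+1}$. By (ii), $A_{q+1}$ is the compression of $A_q+\beta B$ to $W_{q+1}$. The function $e^a-1$ is nonnegative and increasing for $a\ge0$, so interlacing gives
\[
\Phi_{q+1}\le1+\tr(e^{A_q+\beta B}-I).
\]
By (iii), we have $0\le\beta B\le I$ and $\tr(\rho\,\beta B)\le1/j_q$. In particular, $e^{\beta B}\le I+2\beta B$. The Golden--Thompson inequality now yields
\[
\tr e^{A_q+\beta B}\le\tr e^{A_q}+2\tr(e^{A_q}\beta B)\le\Bigl(1+\frac2{j_q}\Bigr)\tr e^{A_q}.
\]
Since $\tr e^{A_q}=\Phi_q-1+j_q$, we arrive at $\Phi_{q+1}\le(1+2/j_q)\Phi_q+2$. This proves \eqref{eq:ind} for $q+1$.

After $n$ steps we have nonzero functions $\psi_1,\dots,\psi_n$. For $l<q$, the function $\psi_l$ is supported in $\{\theta_l>1\}$, while $\psi_q$ is supported in $\{\theta_l<1\}$. So the supports are pairwise disjoint, and
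\[
\Lambda_n^s(\mu)\le C_0t^2\lambda=24C_0^2\,r\log(n+1)\,\lambda .
\]
Letting $\lambda$ decrease to $\lambda_{(n-1)r+1}(\Delta^s_\mu)$ proves the upper bound. The lower bound for $r=1$ is contained in Proposition \ref{pro:compare}.\qed

\section{Optimality of the estimates}\label{sec:sharp}

The first example below is the noisy hypercube, used for the same purpose in \cite[Section 4.4]{LOT} and in \cite{Li}. The second shows that the rank must enter the estimates.

\begin{Pro}\label{pro:sharp}
Let $n\ge2$, and write $\lambda_*=\lambda_{(n-1)r+1}(\Delta^s_\mu)$.
\begin{itemize}
\item[(i)] For each group $\Gamma$ there is a graph with a signature in $\Gamma$ such that $h_n^s(\mu)>0$ and $h_n^s(\mu)\ge\frac14\sqrt{\log n\cdot d_\mu\lambda_*}$.
\item[(ii)] For each $r$ there is a graph with a signature in $U(r)$ such that $h_n^s(\mu)>0$ and $h_n^s(\mu)\ge\frac12\sqrt{r\,d_\mu\lambda_*}$.
\end{itemize}
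By Proposition \ref{pro:compare}, these graphs satisfy $\Lambda_n^s(\mu)\ge\frac1{128}\lambda_*\log n$ and $\Lambda_n^s(\mu)\ge\frac1{32}r\lambda_*$, respectively.
\end{Pro}

\begin{proof}
(i) Let $V=\{\pm1\}^n$ with the uniform probability measure $\mu$ and the trivial signature. Put $\eta=1-1/(2\log n)$, and let $T$ be the Markov operator with kernel $T(u,v)=\prod_l\frac12(1+\eta u_lv_l)$. Set $w_{uv}=2^{-n}T(u,v)$ for $u\ne v$. Then $d_\mu\le1$, and $\Delta_\mu^s$ acts as $I-T$ on each of the $r$ coordinates. The spectrum of $I-T$ begins with $0$, followed by $1-\eta$ with multiplicity $n$. Hence $\lambda_*=1/(2\log n)$.

Among $n$ disjoint sets there is one, say $S$, with $\mu(S)\le1/n$. Bonami's hypercontractive inequality \cite[Chapter 9]{OD} gives $\langle T\one_S,\one_S\rangle\le\mu(S)^{2/(1+\eta)}$. Thus
\[
\phi_\mu^s(S)\ge1-\mu(S)^{(1-\eta)/(1+\eta)}\ge1-e^{-1/4},
\]
and the claim follows.

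(ii) Take the complete graph on $\{0,\dots,r\}$ together with $n-2$ isolated vertices. All weights and vertex measures are equal to $1$, so $d_\mu=r$. At a vertex $u$ of the complete graph, identify $\C^r$ isometrically with $e_u^\perp\subset\C^{r+1}$. Let $s_{uv}:e_v^\perp\to e_u^\perp$ exchange the coordinates $u$ and $v$. For $a\in\C^{r+1}$, the function $f_a(u)=a-a_ue_u$ on the complete graph satisfies
\[
\norm{f_a}_\mu^2=r|a|^2,\qquad Q(f_a)=\sum_{u<v}|a_u-a_v|^2\le(r+1)|a|^2 .
\]
The isolated vertices contribute $(n-2)r$ further dimensions of zero energy. Therefore $d_\mu\lambda_*\le r+1$.

Of any $n$ disjoint nonempty sets, at least two lie in the complete graph. The smaller of these has at most $(r+1)/2$ vertices, which gives $h_n^s(\mu)\ge(r+1)/2$.
\end{proof}

\begin{Rmk}\label{rmk:gap}
For $n\ge2$, the best factor in Theorem \ref{thm:dirichlet} thus lies between constant multiples of $r+\log n$ and of $r\log n$. The two orders agree when $r$ or $n$ is bounded, and in particular for cyclic and magnetic signatures. We do not know the correct order when both parameters are large.
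\end{Rmk}

\section{Magnetic Laplacians on Riemannian manifolds}\label{sec:manifold}

Let $M$ be a closed Riemannian manifold with volume measure $\mu$. Let $D$ be a smooth unitary connection on a Hermitian vector bundle of rank $r$ over $M$. We put $Q(f)=\int|Df|^2d\mu$ and $\Ray(f)=Q(f)/\norm f_\mu^2$, and we denote the eigenvalues of $D^*D$ by $\lambda_1\le\lambda_2\le\cdots$. The magnetic Laplacian $\Delta^{\boldsymbol\alpha}$ of a smooth real $1$-form $\boldsymbol\alpha$ corresponds to the trivial line bundle with $D=d+i\boldsymbol\alpha$. In that case we write $\boldsymbol\alpha$ instead of $D$ as a superscript, and $h_n^{\boldsymbol\alpha}$ below is the constant of \cite[Definition 7.3]{LLPP}.

\begin{Def}
For a Borel set $\Omega\subseteq M$ of positive volume, let
\[
\iota^D(\Omega)=\inf_\tau\int_\Omega|D\tau|\,d\mu,\qquad
\phi^D(\Omega)=\frac{\iota^D(\Omega)+\area(\partial\Omega)}{\vol(\Omega)}.
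\]
Here $\tau$ runs over the smooth unit sections over $\Omega$, and $\area(\partial\Omega)$ is the lower outer Minkowski content. For an open set $\Omega\ne\emptyset$, let $\lambda^D(\Omega)$ be the infimum of $\Ray$ over the nonzero smooth sections with compact support in $\Omega$. We define
\[
h_n^D=\inf\max_{l\in[n]}\phi^D(\Omega_l),\qquad\Lambda_n^D=\inf\max_{l\in[n]}\lambda^D(\Omega_l).
\]
The infima run over $n$ pairwise disjoint sets of the respective kind.
\end{Def}

\begin{Thm}\label{thm:manifold}
There is an absolute constant $C$ such that, for all $M$, $D$ and $n\ge1$,
\[
\tfrac15(h_n^D)^2\le\Lambda_n^D\le C\,r\log(n+1)\,\lambda_{(n-1)r+1}.
\]
In particular, every magnetic potential $\boldsymbol\alpha$ satisfies
\[
\Lambda_n^{\boldsymbol\alpha}\le C\log(n+1)\,\lambda_n(\Delta^{\boldsymbol\alpha}),\qquad
h_n^{\boldsymbol\alpha}\le\sqrt{5C\log(n+1)\,\lambda_n(\Delta^{\boldsymbol\alpha})}.
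\]
\end{Thm}

We use the notation of Section \ref{sec:main}, with $V$ replaced by $M$. Now $W$ consists of smooth sections, and $F(x)$ takes values in the fibre over $x$. The functions $\theta_l$ are required to be Lipschitz. The discrete gradients are replaced by
\[
|\nabla^+\theta|^2=\one_{\{\theta>0\}}|d\theta|^2,\qquad\norm{\nabla P}^2=\norm{dP}^2 .
\]
For a nonnegative Lipschitz function $\theta$, the first expression equals $|d\theta|^2$ almost everywhere. Edges entered Section \ref{sec:main} only in the proofs of Lemma \ref{lem:energy}, Lemma \ref{lem:gauss}(iii) and Lemma \ref{lem:local}, so we need to reprove these three statements.

\begin{Lem}\label{lem:transfer}
The map $P$ and the functions $\theta$ and $\kappa$ are Lipschitz on $M$. Lemmas \ref{lem:energy} and \ref{lem:local} hold on $M$, and Lemma \ref{lem:gauss}(iii) holds for almost every $y\in M$.
\end{Lem}

\begin{proof}
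Parallel transport $s_{xy}$ from $y$ to $x$ along a minimizing geodesic is unitary. Lemma \ref{lem:AY} therefore gives $\norm{U(x)-U(y)}\le\sqrt2\norm{H(x)-s_{xy}H(y)}$. Hence $U$ is Lipschitz, and $\norm{dU}^2\le2\norm{DH}^2$ wherever $U$ is differentiable. Since $m\ge\varepsilon$, the map $P$ is Lipschitz too, and so are $\theta$ and $\kappa$. Moreover, $m\,dP$ is the component of $dU$ orthogonal to $P$. Thus $\int m^2\norm{dP}^2d\mu\le2Q(H)\le4j\lambda$, which implies Lemma \ref{lem:energy}.

Let $P$ be differentiable at $y$. Almost surely, $Z_y\notin\{t,t+2/t\}$, and then
\[
|d\theta(y)|\le t\,\one_{\{Z_y>t\}}|\langle g,dP(y)\rangle|.
\]
The range of $dP(y)$ is orthogonal to $P(y)$, so $\langle g,dP(y)\rangle$ is independent of $Z_y$. It follows that $\Ex|d\theta(y)|^4\le3pt^4\norm{dP(y)}^4$. This implies Lemma \ref{lem:gauss}(iii).

Finally, $\kappa$ vanishes on the open set $\{\theta<1\}$, and $|d\kappa|^2\le|d\theta|^2+\sum_{l<q}|d\theta_l|^2$ almost everywhere. Consequently, almost everywhere,
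\[
\norm{D(\kappa F)}^2\le2\cdot\one_{\{\theta>0\}}\Bigl(\norm{DF}^2+\norm F^2\sum_{l<q}|d\theta_l|^2\Bigr)+2\norm F^2|d\theta|^2 .
\]
Integrating and taking expectations gives Lemma \ref{lem:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
By Lemma \ref{lem:transfer}, Proposition \ref{pro:step} and the induction of Subsection \ref{sub:proof} apply on $M$ with the same constants. For any $\lambda>\lambda_{(n-1)r+1}$, they produce nonzero Lipschitz sections $\psi_1,\dots,\psi_n$ with
\[
\Ray(\psi_l)\le24C_0^2\,r\log(n+1)\,\lambda
\]
such that the open sets $\Omega_l=\{\psi_l\ne0\}$ are pairwise disjoint. The sections $(|\psi_l|-\delta)_+\psi_l/|\psi_l|$ have compact support in $\Omega_l$ and converge to $\psi_l$ in $H^1$ as $\delta\to0$. Smoothing them shows that $\lambda^D(\Omega_l)\le\Ray(\psi_l)$. This proves the upper bound for $\Lambda_n^D$.

For the other inequality we use the coarea formula, as in \cite[Lemma 7.5]{LLPP}. Let $f\not\equiv0$ be a smooth section. Where $f\ne0$, the section $\hat f=f/|f|$ satisfies
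\[
|Df|^2=\bigl|d|f|\bigr|^2+|f|^2|D\hat f|^2.
\]
By Sard's theorem, $M_z=\{|f|^2\ge z\}$ has smooth boundary for almost every $z>0$. For such $z$, let $I(z)=\int_{M_z}|D\hat f|\,d\mu+\area(\partial M_z)$. Then
\[
\int_0^\infty I(z)\,dz=\int_{\{f\ne0\}}|f|\Bigl(|f||D\hat f|+2\bigl|d|f|\bigr|\Bigr)d\mu\le\sqrt{5Q(f)}\,\norm f_\mu .
\]
Since $\int_0^\infty\vol(M_z)\,dz=\norm f_\mu^2$, some $M_z$ of positive volume, contained in $\{f\ne0\}$, satisfies $\phi^D(M_z)\le\sqrt{5\Ray(f)}$. Applying this to almost minimizing sections on $n$ disjoint open sets gives $(h_n^D)^2\le5\Lambda_n^D$.
\end{proof}

\begin{Rmk}\label{rmk:sphere}
The dependence on $n$ in Theorem \ref{thm:manifold} is optimal. Take the unit sphere $M=S^n$ with $n\ge2$ and $\boldsymbol\alpha=0$, so that $\lambda_n=n$ and the Ricci curvature is $n-1$. By the isoperimetric inequality of Bakry and Ledoux \cite{BL}, a Borel set $\Omega$ with $v=\vol(\Omega)/\vol(M)$ satisfies
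\[
\frac{\area(\partial\Omega)}{\vol(M)}\ge\sqrt{n-1}\;\varphi(\Psi^{-1}(v)).
\]
For $v\le\frac12$, the right hand side is at least an absolute constant times $v\sqrt{n\log(1/v)}$. One of any $n$ disjoint sets has $v\le1/n$. Hence $h_n^{0}\ge c_0\sqrt{\lambda_n\log n}$ and $\Lambda_n^0\ge\frac15c_0^2\lambda_n\log n$ for an absolute constant $c_0>0$.
\end{Rmk}

\end{document}
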